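\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\CC}{{\mathcal C}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\tp}{{\mathsf T}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\polylog}{polylog}

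\title{Isomorphism Testing for Graphs Excluding a Vertex-Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
 We prove that, for every graph $H$, isomorphism of graphs excluding $H$ as a vertex-minor can be decided in polynomial time, and that canonical forms can be computed within the same bound.
 This is the dense counterpart of Ponomarenko's theorem for excluded minors.
 It extends the known isomorphism tests for graphs of bounded rank-width (Grohe and Schweitzer, FOCS 2015) and for circle graphs.

 The proof uses no structure theorem.
 The same algorithm also runs in polynomial time on graphs excluding a topological subgraph (Grohe and Marx, SIAM J.\ Comput., 2015), and thus unifies these results on sparse and dense graph classes.
\end{abstract}

\section{Introduction}

No polynomial-time algorithm is known for the Graph Isomorphism Problem (GI).
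Babai \cite{Babai16} showed that quasipolynomial time suffices, and a recent preprint \cite{HajiaghayiJ26} lowers the bound to $n^{O(\log n)}$.
A central theme of the area is therefore to find large classes of graphs on which the problem is tractable.

For sparse graphs this program has been very successful.
Luks \cite{Luks82} treated graphs of bounded degree, and Ponomarenko \cite{Ponomarenko91} treated all proper minor-closed classes.
Grohe and Marx \cite{GroheM15} extended both results to classes excluding a topological subgraph, and Neuen \cite{Neuen20} reduced the running time to $n^{\polylog(h)}$ when the excluded graph has $h$ vertices.
Neuen's algorithm avoids graph structure theory altogether, and he asks whether its techniques can be extended to dense graphs.

For dense graphs, the role of minors is played by vertex-minors.
A \emph{local complementation} at a vertex $v$ complements the subgraph induced by the neighbors of $v$.
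A graph $H$ is a \emph{vertex-minor} of $G$ if a graph isomorphic to $H$ arises from $G$ by local complementations and vertex deletions \cite{Oum05}.
In this theory rank-width corresponds to tree-width, and circle graphs correspond to planar graphs.
Indeed, circle graphs are characterized by three excluded vertex-minors \cite{Bouchet94}, and the graphs excluding $H$ as a vertex-minor have bounded rank-width exactly if $H$ is a circle graph \cite{GeelenKMW23}.

Isomorphism is known to be tractable in these two basic cases.
For bounded rank-width this is a theorem of Grohe and Schweitzer \cite{GroheS15}, later simplified and extended to canonization by Grohe and Neuen \cite{GroheN23}.
For circle graphs see \cite{KaliszKZ22}.
To our knowledge, the case of an arbitrary excluded vertex-minor has remained open.
We settle it.

\begin{theorem}
 \label{thm:main}
 For every graph $H$, there is a polynomial-time algorithm that computes canonical forms of vertex-colored graphs excluding $H$ as a vertex-minor.
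 In particular, GI can be solved in polynomial time on every proper vertex-minor-closed class of graphs.
\end{theorem}

It is natural to expect that such a result requires a global structure theorem for vertex-minors (see \cite{McCarty21} for the conjectured statement and a local version).
We need none.
Instead, we build on the strategy of \cite{Ponomarenko91,GroheNW23,Neuen20}: individualize a vertex, refine the coloring for as long as the resulting ambiguity can be described by a group with restricted composition factors, and recurse on the components that remain.
In the sparse case one splits color classes of small size, and each remaining component has few neighbors.
For dense graphs, the refinement rule, the notion of a component, and the bound on its attachment all have to be replaced.

Our refinement procedure ends in a \emph{$k$-pure} partition of the vertex set.
This is an equitable partition in which the edge density between any two parts is at most $1/k$ or at least $1-1/k$.
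Rounding the densities gives a matrix $F$ over $\FF_2$ whose rows and columns are indexed by the parts.
Complementing all dense pairs gives the \emph{flipped graph}, and we call its connected components \emph{pieces}.
A \emph{region} is the set of all parts met by a piece, and its \emph{rank} is the rank of the corresponding rows of $F$.
A graph is \emph{$k$-tame} if
\begin{enumerate}[label=(\Alph*)]
 \item\label{item:tame-1} its VC-dimension is at most $k$, and
 \item\label{item:tame-2} every region of every $k$-pure partition has rank at most $k$.
\end{enumerate}

\begin{theorem}
 \label{thm:tame}
 For every $k \geq 4$, there is a polynomial-time algorithm that computes canonical forms of vertex-colored $k$-tame graphs.
\end{theorem}

Property \ref{item:tame-1} lets us reach a pure partition.
We show that a pair of parts of intermediate density has an eigenspace of bounded dimension, and we split along this eigenspace.
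By Jordan's theorem on finite linear groups, this introduces no large non-abelian composition factors.
Property \ref{item:tame-2} implies that the vertices of a piece have only boundedly many different neighborhoods outside the piece.
Together, the two properties imply that all pure partitions of a graph have only polynomially many pieces in total, which permits dynamic programming.

Theorem \ref{thm:main} now follows from our main technical result.

\begin{theorem}
 \label{thm:vertex-minor-tame}
 For every graph $H$ there is a number $k \geq 4$ such that every graph excluding $H$ as a vertex-minor is $k$-tame.
\end{theorem}

The sparse analogue \cite[Theorem 4.1]{GroheNW23} is proved by finding many disjoint trees that connect a few given color classes.
Disjoint trees do not suffice here.
They may be arbitrarily long, and a vertex-minor operation cannot simply delete the edges between them.
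We replace them by \emph{bundles}, in which long paths become chains of invertible matrices.
We then turn a bundle into mutually non-adjacent connected graphs by taking Schur complements, and use these graphs to toggle arbitrary edges on a fixed set of vertices.

Bundles also show that graphs excluding a topological subgraph are tame (Theorem \ref{thm:topological-tame}).
So Theorem \ref{thm:tame} contains the theorem of Grohe and Marx as well.
We stress that our exponents grow quickly with the size of the excluded graph.
We do not obtain a polylogarithmic dependence as in \cite{Neuen20}.

Several ingredients have appeared before in other settings.
Flipping an equitable partition and recursing on the components is the basis of \cite{GroheN23}.
Eigenspaces of small dimension were introduced to isomorphism testing by Babai, Grigoryev and Mount \cite{BabaiGM82}, and bounded VC-dimension has recently been used for tournaments by Ra{\ss}mann and Schweitzer \cite{RassmannS26}.
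Describing a flip by a bounded sample of vertices is a known technique in finite model theory (see, e.g., \cite{BonnetDGKMST22}).
Further sources are named where they are used.

After the preliminaries, Section \ref{sec:pure} introduces pure partitions and bounds the number of their pieces.
Section \ref{sec:rank} proves Theorem \ref{thm:vertex-minor-tame}.
Section \ref{sec:groups} describes the refinement procedure, and Section \ref{sec:algorithm} proves Theorem \ref{thm:tame}.

\section{Preliminaries}

\subsection{Graphs and Matrices}

Graphs are finite, simple and undirected.
We write $N(v)$ for the neighborhood of a vertex $v$, $G[X]$ for the subgraph induced by $X$, and $[n] \coloneqq \{1,\dots,n\}$.
A \emph{canonical form} on a class of vertex-colored graphs assigns to each member $G$ an isomorphic colored graph on the vertex set $[|V(G)|]$, such that isomorphic members are assigned equal graphs.

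For a matrix $A$, we write $A[X,Y]$ for the submatrix with rows $X$ and columns $Y$, and $A[X] \coloneqq A[X,X]$.
Unless stated otherwise, matrices are over $\FF_2$ and vectors are columns.
The empty matrix counts as invertible.

\subsection{Vertex-Minors}

We write $G * v$ for the result of a local complementation at $v$.
A \emph{matrix of $G$} is a symmetric matrix that agrees with the adjacency matrix of $G$ off the diagonal.
The diagonal is arbitrary.
Let $S \subseteq V(G)$ and $R \coloneqq V(G) \setminus S$.
To \emph{eliminate} $S$ means to choose a matrix $A$ of $G$ for which $A[S]$ is invertible, and to pass to the graph on $R$ given by the Schur complement
\[A/S \coloneqq A[R] + A[R,S]\,A[S]^{-1}A[S,R].\]
Only edges between vertices that have a neighbor in $S$ can change.
The following is standard.

\begin{fact}
 \label{fact:elimination}
 Every set of vertices can be eliminated, and the result is a vertex-minor.
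 Eliminating a single vertex $v$ gives $(G*v)-v$.
 Every sequence of deletions and eliminations is equivalent to the deletion of one set followed by the elimination of one set.
\end{fact}

\begin{proof}
 As a function of the diagonal, $\det A[S]$ is a non-zero multilinear polynomial, so it takes the value $1$.
 The formula for a single vertex is immediate.
 If $A[\{u,v\}]$ has zero diagonal and $uv$ is an edge, then $A/\{u,v\}$ is a matrix of $(G*u*v*u)-u-v$ (see \cite{Oum05}).
 Every non-empty invertible $A[S]$ has such a principal submatrix or a non-zero diagonal entry.
 So the identity $(A/S_1)/S_2 = A/(S_1 \cup S_2)$ shows by induction that eliminations give vertex-minors.
 It also gives the last statement, because deleting a vertex outside $S$, or changing its diagonal entry, commutes with passing to $A/S$.
\end{proof}

\subsection{VC-Dimension}

A set $X \subseteq V(G)$ is \emph{shattered} if each of its subsets has the form $N(v) \cap X$ for some $v \in V(G)$.
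The \emph{VC-dimension} of $G$ is the largest size of a shattered set.
It does not increase in induced subgraphs.
We use the following form of the sampling theorem of Vapnik and Chervonenkis.

\begin{theorem}[\cite{VapnikC71}]
 \label{thm:sample}
 For all $k \geq 1$ and $\eta > 0$ there is a number $s = s(k,\eta)$ with the following property.
 Let $G$ have VC-dimension at most $k$ and let $\emptyset \neq Q \subseteq V(G)$.
 Then there are $q_1,\dots,q_s \in Q$, not necessarily distinct, such that
 \[\left|\frac{|\{i \in [s] \mid q_i \in X\}|}{s} - \frac{|X \cap Q|}{|Q|}\right| < \eta\]
 for every set $X$ of the form $N(u)$ or $N(u) \mathbin{\triangle} N(v)$ with $u,v \in V(G)$.
\end{theorem}

We call such a sequence an \emph{$\eta$-sample} of $Q$.
The next lemma, which is folklore, gives Property \ref{item:tame-1}.

\begin{lemma}
 \label{la:vc-bound}
 For every graph $H$, the graphs excluding $H$ as a vertex-minor have bounded VC-dimension.
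\end{lemma}

\begin{proof}
 Let $h \coloneqq |V(H)|$.
 Suppose that $G$ excludes $H$ and has a shattered set $X$ of large size $d$.
 There are $2^d-d$ vertices outside $X$ with pairwise different neighborhoods in $X$.
 As $H$ is not an induced subgraph of $G$, a theorem of Erd\H{o}s and Hajnal \cite{ErdosH89} gives a clique or an independent set $W$ of size at least $2^{c\sqrt{d}}$ among them, where $c > 0$ depends only on $H$.
 If $W$ is a clique, we eliminate one of its vertices.
 This makes the rest independent and keeps their neighborhoods in $X$ distinct.

 So we may assume that $W$ is independent and, since $d$ is large, that $|W| > \sum_{i<h}\binom{d}{i}$.
 By the Sauer--Shelah lemma there is a set $X' \subseteq X$ of size $h$ all of whose subsets have the form $N(w) \cap X'$ with $w \in W$.
 A local complementation at a vertex $w \in W$ with $N(w) \cap X' = \{x,y\}$ toggles only the pair $xy$ within $X'$, and changes no neighborhood of a vertex of $W$.
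 So we can create $H$ on $X'$, a contradiction.
\end{proof}

\section{Pure Partitions and Their Pieces}
\label{sec:pure}

A partition $\CP$ of $V(G)$ is \emph{equitable} if, for all $P,Q \in \CP$, the number
\[\delta(P,Q) \coloneqq \frac{|N(v) \cap Q|}{|Q|}\]
is the same for all $v \in P$.
The case $P = Q$ is included.
Double counting gives $\delta(P,Q) = \delta(Q,P)$.
We write $P_v$ for the part containing $v$.

\begin{definition}
 Let $k \geq 4$.
 An equitable partition $\CP$ is \emph{$k$-pure} if for all $P,Q \in \CP$ there is an $F(P,Q) \in \{0,1\}$ such that $|\delta(P,Q) - F(P,Q)| \leq 1/k$.
 We regard $F$ as a symmetric matrix over $\FF_2$.

 The \emph{flipped graph} $G^\CP$ arises from $G$ by toggling all pairs of distinct vertices $u,v$ with $F(P_u,P_v) = 1$.
 The vertex sets of its connected components are the \emph{pieces} of $\CP$.

 The \emph{link graph} $L$ has vertex set $\CP$, and two distinct parts are adjacent if $G^\CP$ has an edge between them.
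 The vertex sets of the connected components of $L$ are the \emph{regions} of $\CP$.
 The \emph{rank} of a region $\CR$ is $\rk F[\CR,\CP]$.
\end{definition}

A graph is \emph{$k$-tame} if it has Properties \ref{item:tame-1} and \ref{item:tame-2}.
Vertex colors play no role in this definition.

A $k$-pure partition $\CP$ is also equitable for $G^\CP$, and all its densities in $G^\CP$ are at most $1/k$.
This has two consequences.
First, every piece lies in the union of a single region and meets every part of that region.
Second, if a region has at least two parts, then each of them has at least $k$ vertices.

Let $Z \subseteq V(G)$.
Two vertices $u,v \in Z$ are in the same \emph{boundary class} of $Z$ if $N(u) \setminus Z = N(v) \setminus Z$.

\begin{lemma}
 \label{la:few-pieces}
 For every $k \geq 4$ there is a constant $c$ such that the following holds for every $k$-tame graph $G$ with $n \geq 2$ vertices.
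 At most $n^c$ subsets of $V(G)$ occur as a piece of some $k$-pure partition, and each of them has at most $2^k$ boundary classes.
\end{lemma}

\begin{proof}
 Let $Z$ be a piece of a $k$-pure partition $\CP$, and let $\CR$ be its region, of rank $\rho \leq k$.
 Vertices $u \in Z$ and $w \notin Z$ are adjacent in $G$ exactly if $F(P_u,P_w) = 1$.
 Since $F[\CR,\CP]$ has at most $2^k$ different rows, there are at most $2^k$ boundary classes.

 Choose $P_1,\dots,P_\rho \in \CR$ and $Q_1,\dots,Q_\rho \in \CP$ such that $B \coloneqq (F(P_i,Q_j))_{i,j}$ is invertible.
 For $w \in V(G)$ define the vectors $a(w) \coloneqq (F(P_w,Q_j))_j$ and $b(w) \coloneqq (F(P_i,P_w))_i$.
 As $F[\CR,\CP]$ has rank $\rho$,
 \begin{equation}
  \label{eq:reconstruct}
  F(P_u,P_w) = a(u)^\tp B^{-1} b(w) \qquad\text{for all } u \in Z,\ w \in V(G).
 \end{equation}
 Take a $\frac14$-sample of each of the chosen parts.
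 All densities are at most $\frac14$ or at least $\frac34$.
 So an entry of $a(w)$ or $b(w)$ equals $1$ exactly if $w$ is adjacent to a majority of the corresponding sample.

 Hence, by \eqref{eq:reconstruct}, the graph $G$, the samples and $B$ determine the neighborhood in $G^\CP$ of every $u \in Z$.
 Given in addition one vertex of $Z$, a breadth-first search recovers $Z$.
 There are at most $(k+1)2^{k^2}n^{2ks+1}$ such descriptions, where $s = s(k,\frac14)$.
\end{proof}

\section{Bounding the Rank of a Region}
\label{sec:rank}

In this section we prove Theorem \ref{thm:vertex-minor-tame}.
Section \ref{subsec:bundles} connects any few parts of a region by a wide bundle in the flipped graph.
Section \ref{subsec:straighten} turns the bundle into mutually non-adjacent connected graphs.
These operations take place in the flipped graph, so we attach vectors to the vertices that record the flip.
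Section \ref{subsec:extract} uses them to return to $G$ and to create the excluded vertex-minor.

\subsection{Constructing Bundles}
\label{subsec:bundles}

Fix a graph $G$ and a $k$-pure partition $\CP$ with link graph $L$.
In this subsection, adjacency always refers to $G^\CP$.
For a subset $X$ of a part $P$ let $\mu(X) \coloneqq |X|/|P|$.

Let $P_0,\dots,P_\ell$ be a path in $L$ with $\ell \geq 1$.
Let $M_i$ be the $P_{i-1} \times P_i$ adjacency matrix, and let $D_i$ be the diagonal $P_i \times P_i$ matrix that has an indeterminate $z_v$ for each $v \in P_i$.
The \emph{transfer matrix} of the path is
\[M \coloneqq M_1D_1M_2D_2 \cdots D_{\ell-1}M_\ell,\]
viewed over the field of rational functions in the $z_v$ with coefficients in $\FF_2$.
The next lemma is in the spirit of Schrijver's linking systems \cite{Schrijver79}.
The important point is that its bound does not depend on $\ell$.

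\begin{lemma}
 \label{la:transfer}
 Let $X \subseteq P_0$ and $Y \subseteq P_\ell$.
 \begin{enumerate}
  \item\label{item:transfer-1} $M[X,Y]$ is invertible if and only if there are sets $X_i \subseteq P_i$ with $X_0 = X$ and $X_\ell = Y$ such that all matrices $M_i[X_{i-1},X_i]$ are invertible.
  \item\label{item:transfer-2} $\rk M[X,Y] \geq \frac{k}{2}\big(\mu(X) + \mu(Y) - 1\big)$.
 \end{enumerate}
\end{lemma}

\begin{proof}
 If $|X| = |Y|$, the Cauchy--Binet formula gives
 \[\det M[X,Y] = \sum_{X_1,\dots,X_{\ell-1}} \ \prod_{i=1}^{\ell}\det M_i[X_{i-1},X_i] \prod_{i=1}^{\ell-1}\prod_{v \in X_i} z_v,\]
 where all $X_i$ have size $|X|$.
 Different terms have different monomials, which proves Part \ref{item:transfer-1}.

 We prove Part \ref{item:transfer-2} by induction on $\ell$.
 Let $\ell = 1$.
 The edges between $P_0$ and $P_1$ form a non-empty biregular graph.
 So the fraction of these edges that join $X$ to $Y$ is at least $\mu(X)+\mu(Y)-1$.
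 Take a maximal identity submatrix of $M[X,Y]$, with rows $x_1,\dots,x_j$ and columns $y_1,\dots,y_j$.
 By maximality, every edge between $X$ and $Y$ has an end in one of the sets $N(y_i) \cap P_0$ or $N(x_i) \cap P_1$.
 Each of these $2j$ sets has measure at most $1/k$, and so meets at most a $1/k$ fraction of the edges.
 Hence $2j/k \geq \mu(X)+\mu(Y)-1$.

 For $\ell > 1$ write $M = M'D_{\ell-1}M_\ell$.
 By Cauchy--Binet, $\rk M[X,Y]$ is the largest size of a subset of $P_{\ell-1}$ that indexes both independent columns of $M'[X,P_{\ell-1}]$ and independent rows of $M_\ell[P_{\ell-1},Y]$.
 By the matroid intersection theorem \cite{Edmonds70}, there is a set $W \subseteq P_{\ell-1}$ with
 \[\rk M[X,Y] = \rk M'[X,W] + \rk M_\ell[P_{\ell-1} \setminus W,Y].\]
 By induction this is at least $\frac{k}{2}(\mu(X)+\mu(W)-1) + \frac{k}{2}(\mu(Y)-\mu(W))$.
\end{proof}

\begin{definition}
 A \emph{bundle of width $r$} is a graph together with a partition of its vertex set into \emph{layers} of size $r$, a family of pairwise disjoint \emph{clusters}, and a family of pairwise disjoint \emph{threads}, subject to the following conditions.
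 \begin{enumerate}[label=(B.\arabic*)]
  \item A cluster is a non-empty set of layers. Their union induces a graph with $r$ connected components, called \emph{strands}, and each strand has exactly one vertex in each layer of the cluster.
  \item A thread is a sequence of distinct layers $S_0,\dots,S_\ell$. The layers $S_0$ and $S_\ell$ belong to different clusters, and the others belong to no cluster. The adjacency matrix between $S_{i-1}$ and $S_i$ is invertible for all $i \in [\ell]$.
  \item Every layer belongs to a cluster or a thread. The clusters as nodes and the threads as edges form a tree.
  \item Every edge lies within a layer, within a cluster, or between consecutive layers of a thread.
 \end{enumerate}
 A layer is \emph{free} if it belongs to no thread.
\end{definition}

\begin{lemma}
 \label{la:bundle}
 Let $m \geq 2$, $r \geq 1$ and $k \geq 80m^2r$.
 Let $\CT \subseteq \CY_0 \subseteq \CP$ be such that $|\CT| = m$ and $L[\CY_0]$ is connected.
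 Then some induced subgraph of $G^\CP$ is a bundle of width $r$ with at most $2m$ clusters, such that its layers lie in distinct parts from $\CY_0$, and every part from $\CT$ contains a free layer.
\end{lemma}

\begin{proof}
 We first fix the shape of the bundle.
 Let $\CY$ be inclusion-minimal such that $\CT \subseteq \CY \subseteq \CY_0$ and $L[\CY]$ is connected, and let $T$ be a spanning tree of $L[\CY]$.
 Every node outside $\CT$ is a cut vertex of $L[\CY]$, so all leaves of $T$ lie in $\CT$.
 Call a node \emph{plain} if it lies outside $\CT$ and has degree two in $T$.
 There are at most $2m$ nodes that are not plain, and their degrees in $T$ sum to at most $4m$.
 Let $\CK$ consist of these nodes and their neighbors in $T$.
 Then $|\CK| \leq 6m$.

 The clusters will be the components of $T[\CK]$, of which there are at most $2m$.
 Each component of $T - \CK$ is a path of plain nodes, and together with its two neighbors in $\CK$ it will form a thread.
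 An end of a thread is plain, and one of its two neighbors in $T$ is not plain.
 So the threads are pairwise disjoint and avoid $\CT$.

 Consider an edge of $L[\CY]$ that is not in $T$.
 The path in $T$ between its ends has no plain inner node, since such a node would not be a cut vertex of $L[\CY]$.
 Hence this path lies in $\CK$, and the edge lies within a cluster.
 So (B.3) and (B.4) hold for every choice of layers $S_P \subseteq P$, $P \in \CY$.

 It remains to choose the layers so that (B.1) and (B.2) hold.
 We start with empty layers and show how to pass from width $s < r$ to width $s+1$.

 A \emph{candidate} for a cluster $\CC$ is a connected set consisting of one vertex from each part of $\CC$.
 We draw a random candidate as follows.
 Choose a uniformly random vertex in one part, and then follow the tree $T[\CC]$, always choosing a uniformly random neighbor in the next part.
 Since $\CP$ is equitable, each chosen vertex is uniformly distributed in its part.
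 A candidate is \emph{fresh} if it is disjoint from, and has no edge to, the $s$ present strands of $\CC$.
 Each of the $s|\CC|$ vertices of these strands is equal or adjacent to at most $1+|P|/k \leq 2|P|/k$ vertices of a part $P \in \CC$.
 So the random candidate fails to be fresh with probability at most $2s|\CC|^2/k$.

 Root the tree of clusters.
 We define \emph{good} candidates from the leaves upwards.
 Let $P_0,\dots,P_\ell$ be a thread from a cluster $\CC'$ to its parent $\CC$, with transfer matrix $M$.
 Let $X \subseteq P_0$ be the set of vertices that lie on a good candidate for $\CC'$.
 Call $y \in P_\ell \setminus S_{P_\ell}$ \emph{blocked} if
 \[M[S_{P_0} \cup \{x\},\, S_{P_\ell} \cup \{y\}] \text{ is singular for all } x \in X.\]
 A candidate for $\CC$ is good if it is fresh and contains no vertex that is blocked with respect to a thread from a child.
 Let $\beta(\CC)$ be the probability that the random candidate for $\CC$ is not good.

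 For the thread above we have $\mu(X) \geq 1-\beta(\CC')$.
 Let $Y$ be the set of its blocked vertices.
 The matrix $M[S_{P_0},S_{P_\ell}]$ is invertible by Lemma \ref{la:transfer}(\ref{item:transfer-1}), and its Schur complement in $M[S_{P_0} \cup X,S_{P_\ell} \cup Y]$ is zero by the definition of $Y$.
 So the latter matrix has rank $s$, and Lemma \ref{la:transfer}(\ref{item:transfer-2}) yields $\mu(Y) \leq \beta(\CC') + 2s/k$.
 Therefore
 \[\beta(\CC) \leq \frac{2s|\CC|^2}{k} + \sum_{\CC' \text{ child of } \CC}\Big(\beta(\CC') + \frac{2s}{k}\Big).\]
 At the root this gives $\beta \leq \frac{2s}{k}(36m^2+2m) < 1$.

 So the root has a good candidate.
 Going down the tree, we choose a good candidate for every cluster such that, for each thread, the transfer matrix is invertible on the two enlarged end layers.
 We add these candidates as new strands.
 Finally, we discard the inner layers of all threads and choose new ones of size $s+1$ by Lemma \ref{la:transfer}(\ref{item:transfer-1}).
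\end{proof}

Bundles immediately settle the sparse case.
The next theorem is not needed for Theorem \ref{thm:main}, and its proof follows the idea of \cite[Theorem 4.1]{GroheNW23}.

\begin{theorem}
 \label{thm:topological-tame}
 Every graph $G$ that excludes $K_h$ as a topological subgraph is $k$-tame for some $k = O(h^4)$.
\end{theorem}

\begin{proof}
 Let $h \geq 2$.
 Suppose that a set $X$ of size $2h+1$ is shattered, and take $X' \subseteq X$ of size $h$.
 Each pair in $X'$ equals $N(v) \cap X'$ for at least $2^{h+1} > |X|$ vertices $v$, and hence for some $v \notin X$.
 This gives a subdivision of $K_h$.
 So the VC-dimension is at most $2h$.

 Every subgraph of $G$ has average degree at most $ah^2$ for an absolute constant $a$ \cite{BollobasT98,KomlosS96}.
 Let $k \geq \max\{40h^4,2ah^2\}$, and suppose that a region $\CR$ of a $k$-pure partition $\CP$ has rank at least $h$.
 Its parts have size at least $k$.
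 Hence $F[\CR] = 0$, as otherwise $G$ has a subgraph of minimum degree at least $3k/4$.
 So $G$ and $G^\CP$ agree on the union of $\CR$, and there are distinct $P_1,\dots,P_h \in \CR$ and distinct $Q_1,\dots,Q_h \notin \CR$ with $F(P_i,Q_i) = 1$.
 A vertex $x_i \in Q_i$ is adjacent in $G$ to all of $P_i$.

 Apply Lemma \ref{la:bundle} with $\CT = \{P_1,\dots,P_h\}$, $\CY_0 = \CR$ and $r = \binom{h}{2}$.
 Consecutive layers of a thread are joined by a perfect matching, since their adjacency matrix is invertible.
 These matchings and the strands form $r$ disjoint connected subgraphs, each meeting every $P_i$.
 Using one of them for each pair $x_ix_j$, we obtain a subdivision of $K_h$.
\end{proof}

\subsection{Straightening Bundles}
\label{subsec:straighten}

A \emph{tagged graph} consists of a graph, a vector $\nu(v) \in \FF_2^\rho$ for each vertex $v$, called its \emph{tag}, and a symmetric $\rho \times \rho$ matrix $\Sigma$, called the \emph{record}.
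Let $N_X$ be the matrix with rows $\nu(v)^\tp$, $v \in X$.
Deleting a vertex changes neither the other tags nor the record.
When a set $S$ is eliminated using a matrix $A$, and $R$ is the set of remaining vertices, the new tags and the new record are
\begin{equation}
 \label{eq:tags}
 N'_R \coloneqq N_R + A[R,S]\,A[S]^{-1}N_S, \qquad \Sigma' \coloneqq \Sigma + N_S^\tp A[S]^{-1}N_S.
\end{equation}
In other words, with $N \coloneqq N_{S \cup R}$, we take the Schur complement of $S$ in $\left(\begin{smallmatrix}A & N\\ N^\tp & \Sigma\end{smallmatrix}\right)$.
So the last statement of Fact \ref{fact:elimination} also holds for tagged graphs.
Only vertices with a neighbor in $S$ can change their tag.
Eliminating a single vertex $v$ adds $\nu(v)$ to the tags of its neighbors and $\nu(v)\nu(v)^\tp$ to the record.

For a subspace $W \leq \FF_2^\rho$ let $\Sq(W)$ be the span of all matrices $ww^\tp$, $w \in W$.
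If $a$ and $b$ range over a spanning set of $W$, then the matrices $aa^\tp$ and $ab^\tp+ba^\tp$ span $\Sq(W)$.
By \eqref{eq:tags}, if all tags lie in $W$, then they stay in $W$, and the record only changes by elements of $\Sq(W)$.

We first deal with a single invertible matrix, by a cleaning argument similar to those of Kwon and Oum \cite{KwonO14}.

\begin{lemma}
 \label{la:matching}
 For every $q \geq 1$ there is a number $g(q)$ with the following property.
 Consider a graph with vertex set $X \uplus Y$ whose $X \times Y$ adjacency matrix has rank at least $g(q)$.
 Then deletions and eliminations turn it into a graph that consists of $q$ disjoint edges, each joining a vertex of $X$ to a vertex of $Y$.
\end{lemma}

\begin{proof}
 Ding, Oporowski, Oxley and Vertigan \cite{DingOOV96} showed that every $0/1$-matrix with sufficiently many distinct columns contains, up to permuting rows and columns, a large identity matrix, the complement of a large identity matrix, or a large triangular matrix of ones.
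 We apply this result and then Ramsey's theorem.
 After deleting vertices we may thus assume that $X = \{x_1,\dots,x_n\}$ and $Y = \{y_1,\dots,y_n\}$ with $n \geq 2q+4$, that each of $X$ and $Y$ is a clique or independent, and that $x_iy_j$ is an edge exactly if $i \diamond j$, where $\diamond$ is one of $=$, $\neq$ and $\leq$.
 Each of the following steps removes one index, after which we renumber.

 Suppose that $\diamond$ is $\neq$.
 If both sides are independent, delete $x_n$ and eliminate $y_n$, which turns $X$ into a clique.
 So by symmetry we may assume that $X$ is a clique.
 Delete $y_n$ and eliminate $x_n$.
 This complements the whole graph, so $\diamond$ becomes $=$.

 Now let $\diamond$ be $=$ or $\leq$.
 Then $y_n$ is the only neighbor of $x_n$ in $Y$, and $x_1$ is the only neighbor of $y_1$ in $X$.
 If $X$ is a clique, delete $y_n$ and eliminate $x_n$.
 If $Y$ is a clique, delete $x_1$ and eliminate $y_1$.
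 Afterwards both sides are independent and $n \geq 2q$.
 If $\diamond$ is $=$, we are done.

 Otherwise, let $M$ be the triangular $X \times Y$ adjacency matrix and let $O$ be the set of odd indices.
 Eliminate all vertices of even index, using the zero diagonal.
 Both sides stay independent, and the new adjacency matrix between them is the Schur complement of the even indices in $M$, that is, the inverse of $(M^{-1})[O]$.
 The matrix $M^{-1}$ has ones exactly at the positions $(i,i)$ and $(i,i+1)$.
 So $(M^{-1})[O]$ is the identity matrix.
\end{proof}

\begin{lemma}
 \label{la:straighten}
 For all $c,q \geq 1$ there is a number $r(c,q)$ with the following property.
 Every tagged bundle with at most $c$ clusters and width at least $r(c,q)$ can be turned, by deletions and eliminations, into a tagged graph with exactly $q$ connected components, each of which contains a vertex of every free layer with its original tag.
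\end{lemma}

\begin{proof}
 If there is one cluster, we keep $q$ of its strands.
 By induction, it suffices to turn a bundle with $c \geq 2$ clusters and width at least $g(q')$ into a bundle with $c-1$ clusters and width $q'$, in such a way that every free layer shrinks to a free layer and keeps its tags.

 Take a thread $S_0,\dots,S_\ell$ between clusters $\CC$ and $\CC'$.
 If $\ell \geq 2$, eliminate $S_1$.
 This only affects edges and tags within $S_0 \cup S_2$.
 There were no edges between $S_0$ and $S_2$, so their new adjacency matrix is $A[S_0,S_1]A[S_1]^{-1}A[S_1,S_2]$, which is invertible.
 Repeating this, we obtain an invertible matrix between $X \coloneqq S_0$ and $Y \coloneqq S_\ell$.
 Apart from the removal of the inner layers, only edges and tags within $X \cup Y$ have changed.

 Lemma \ref{la:matching} provides operations that turn the graph induced on $X \cup Y$ into a perfect matching between sets $X' \subseteq X$ and $Y' \subseteq Y$ of size $q'$.
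 Before performing them, we shrink the rest of the bundle.
 Select the strands of $\CC$ through $X'$ and the strands of $\CC'$ through $Y'$.
 Then propagate the selection outwards through the tree of clusters.
 Along a thread, use that any $q'$ rows of an invertible matrix contain an invertible $q' \times q'$ submatrix.
 On arriving at a cluster, select the strands through the selected vertices.
 Delete all unselected vertices outside $X \cup Y$.

 The layers $X$ and $Y$ belong to no other thread.
 So the vertices of $(X \setminus X') \cup (Y \setminus Y')$ now have no neighbors outside $X \cup Y$.
 Hence the operations from Lemma \ref{la:matching} affect no edges or tags other than those within $X \cup Y$.
 After performing them, the selected strands of $\CC$ and $\CC'$ are joined in pairs and form the $q'$ strands of a single cluster.
\end{proof}

Each of the resulting components can be used to change the record.

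\begin{lemma}
 \label{la:span}
 Let $Y$ be a connected tagged graph whose tags span $W$.
 Let $\CS(Y)$ be the set of matrices that can be added to the record by deletions and eliminations that remove all of $Y$.
 Then $0 \in \CS(Y)$, and $\CS(Y)$ spans $\Sq(W)$.
\end{lemma}

\begin{proof}
 Clearly $0 \in \CS(Y) \subseteq \Sq(W)$.
 Write $w^{[2]} \coloneqq ww^\tp$.
 Let $v_1,\dots,v_j$ be an induced path and put $s_i \coloneqq \nu(v_1)+\dots+\nu(v_i)$.
 Deleting all other vertices and then eliminating $v_1,\dots,v_j$ one after the other adds $\sum_{i \leq j}s_i^{[2]}$ to the record.
 Comparing with the path $v_1,\dots,v_{j-1}$, we see that $s_j^{[2]}$ lies in the span of $\CS(Y)$.
 In particular, this span contains $a^{[2]}$ for every tag $a$.

 Now take two distinct vertices with tags $a$ and $b$.
 Join them by an induced path, and let $s$ be the sum of the tags of its inner vertices.
 Applying the above to this path and its subpaths, we find that the span contains
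 \[(a+s+b)^{[2]} + (a+s)^{[2]} + (s+b)^{[2]} + s^{[2]} = ab^\tp+ba^\tp.\qedhere\]
\end{proof}

\subsection{Creating the Vertex-Minor}
\label{subsec:extract}

Let $J$ be a tagged graph and let $\Phi$ be a symmetric $\rho \times \rho$ matrix.
We write $J^\Phi$ for the graph obtained from $J$ by toggling all pairs of distinct vertices $u,v$ with $\nu(u)^\tp\Phi\,\nu(v) = 1$.
The next lemma translates operations on $J$ into operations on $J^\Phi$.

\begin{lemma}
 \label{la:unflip}
 Let $J$ be a tagged graph with record $0$, and let $J'$ be obtained from $J$ by deletions and eliminations.
 Suppose that the record $\Sigma$ of $J'$ satisfies $\Sigma\Phi\Sigma = 0$, and let $\Psi \coloneqq \Phi + \Phi\Sigma\Phi$.
 Then $(J')^\Psi$ is a vertex-minor of $J^\Phi$.
\end{lemma}

\begin{proof}
 We may assume that $J'$ arises by eliminating a single set $S$, using a matrix $A$.
 Let $R \coloneqq V(J')$, $B \coloneqq A[S]$ and $C \coloneqq A[S,R]$.
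 By \eqref{eq:tags} we have $\Sigma = N_S^\tp B^{-1}N_S$, and the tags of $J'$ are the rows of $N' \coloneqq N_R + C^\tp B^{-1}N_S$.
 With $N \coloneqq N_{S \cup R}$, the matrix $\widetilde A \coloneqq A + N\Phi N^\tp$ is a matrix of $J^\Phi$.

 We first check that $\widetilde A[S] = B + N_S\Phi N_S^\tp$ is invertible.
 Let $x$ be in its kernel and put $y \coloneqq N_S^\tp x$.
 Then $x = B^{-1}N_S\Phi y$.
 So $y = \Sigma\Phi y = \Sigma\Phi\Sigma\Phi y = 0$, and hence $x = 0$.

 Let $X \coloneqq B^{-1}(C + N_S\Psi N'^\tp)$.
 Then $N_S^\tp X + N_R^\tp = (I+\Sigma\Psi)N'^\tp$.
 Since $\Phi + \Phi\Sigma\Psi = \Psi$, it follows that
 \begin{equation}
  \label{eq:unflip}
  \Phi(N_S^\tp X + N_R^\tp) = \Psi N'^\tp.
 \end{equation}
 Therefore
 \[\widetilde A[S]X = C + N_S\Psi N'^\tp + N_S\Phi N_S^\tp X = C + N_S\Phi N_R^\tp = \widetilde A[S,R].\]
 Using \eqref{eq:unflip} once more, we obtain
 \begin{align*}
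  \widetilde A/S &= A[R] + N_R\Phi N_R^\tp + (C^\tp + N_R\Phi N_S^\tp)X\\
                 &= A[R] + C^\tp X + N_R\Psi N'^\tp = A/S + N'\Psi N'^\tp.
 \end{align*}
 This is a matrix of $(J')^\Psi$, so Fact \ref{fact:elimination} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vertex-minor-tame}]
 Let $h \coloneqq |V(H)| \geq 1$ and put
 \[m_0 \coloneqq 2h+2, \qquad q \coloneqq m_0 + \binom{m_0+1}{2}, \qquad r \coloneqq r(2m_0,q).\]
 Let $k$ be at least $80m_0^2r$ and at least the bound from Lemma \ref{la:vc-bound}.
 Then Property \ref{item:tame-1} holds for all graphs excluding $H$.
 Suppose that a $k$-pure partition $\CP$ of a graph $G$ has a region $\CR$ of rank greater than $k$.
 We show that $H$ is a vertex-minor of $G$.

 \medskip\noindent\emph{Choosing the tags.}
 For $\CY \subseteq \CR$ consider the rank of $F[\CY,\CY \cup (\CP \setminus \CR)]$.
 It is at most one if $|\CY| = 1$, it exceeds $k$ if $\CY = \CR$, and adding one part to $\CY$ increases it by at most two.
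 Growing a connected set one part at a time, we thus find $\CY_0 \subseteq \CR$ such that $L[\CY_0]$ is connected and
 \[m \coloneqq \rk F[\CY_0,\CW] \in \{2h+1,2h+2\}, \qquad\text{where } \CW \coloneqq \CY_0 \cup (\CP \setminus \CR).\]
 Let $\rho \coloneqq \rk F[\CW]$.
 Factoring out the kernel of this symmetric matrix, we obtain an invertible symmetric $\rho \times \rho$ matrix $\Phi$ and vectors $\nu(P)$, $P \in \CW$, that span $\FF_2^\rho$ and satisfy $F(P,Q) = \nu(P)^\tp\Phi\,\nu(Q)$.
 The vectors $\nu(P)$ with $P \in \CY_0$ span a subspace $W$ of dimension $m$.
 Choose a set $\CT \subseteq \CY_0$ of $m$ parts whose vectors form a basis of $W$.

 Apply Lemma \ref{la:bundle} to obtain a bundle of width $r$.
 Let $D$ be the union of the parts outside $\CR$, and let $J$ be the subgraph of $G^\CP$ induced by the bundle and $D$.
 There are no edges between the bundle and $D$ in $J$.
 Give each vertex $v$ the tag $\nu(P_v)$, and let the record be $0$.
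 Then $J^\Phi$ is an induced subgraph of $G$.

 \begin{claim}
  \label{cl:any-record}
  There is a graph $J'$, with tags that span $\FF_2^\rho$, such that for every $\Sigma \in \Sq(W)$ we can obtain $J'$ with these tags and with record $\Sigma$ from $J$ by deletions and eliminations.
 \end{claim}
 \begin{proof}
  Apply Lemma \ref{la:straighten} to the bundle.
  This does not affect $D$.
  All tags in the bundle lie in $W$.
  So the record becomes some $\Sigma_0 \in \Sq(W)$, and the tags of each of the $q$ components lie in $W$ and include $\nu(P)$ for all $P \in \CT$.
  Assign one component to each $P \in \CT$, and delete all of it except for one vertex with tag $\nu(P)$.
  Let $J'$ be induced by these $m$ vertices and $D$.
  Its tags span $\FF_2^\rho$.

  At least $\binom{m+1}{2} \geq \dim\Sq(W)$ components $Y_1,Y_2,\dots$ are left.
  By Lemma \ref{la:span}, every set $\CS(Y_i)$ spans $\Sq(W)$.
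  So we can greedily choose a basis $\Sigma_1,\Sigma_2,\dots$ of $\Sq(W)$ with $\Sigma_i \in \CS(Y_i)$.
  Write $\Sigma+\Sigma_0 = \sum_{i \in I}\Sigma_i$.
  For $i \in I$ remove $Y_i$ in a way that adds $\Sigma_i$ to the record, and delete all other components $Y_i$.
 \end{proof}

 \noindent\emph{Choosing the record.}
 The map $w \mapsto w^\tp\Phi w$ is linear over $\FF_2$.
 So $\Phi$ is alternating on a subspace of $W$ of dimension at least $m-1 \geq 2h$.
 Hence there is a subspace $W' \leq W$ of dimension $h$ with $u^\tp\Phi w = 0$ for all $u,w \in W'$.
 Since $\Phi$ is invertible and the tags of $J'$ span $\FF_2^\rho$, the maps $w \mapsto \nu(x)^\tp\Phi w$ with $x \in V(J')$ span the dual space of $W'$.
 So there are vertices $x_1,\dots,x_h$ of $J'$ and a basis $b_1,\dots,b_h$ of $W'$ such that $\nu(x_i)^\tp\Phi\,b_j = 1$ exactly if $i = j$.

 For a symmetric $h \times h$ matrix $T$ let $\Sigma \coloneqq \sum_{i,j}T_{ij}b_ib_j^\tp$.
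 Then $\Sigma \in \Sq(W)$ and $\Sigma\Phi\Sigma = 0$.
 By Claim \ref{cl:any-record} and Lemma \ref{la:unflip}, the graph $(J')^{\Phi+\Phi\Sigma\Phi}$ is a vertex-minor of $G$.
 As $\nu(x_i)^\tp\Phi\Sigma\Phi\,\nu(x_j) = T_{ij}$, it differs from the fixed graph $(J')^\Phi$ on the pair $x_ix_j$ exactly if $T_{ij} = 1$.
 For a suitable $T$, the vertices $x_1,\dots,x_h$ therefore induce $H$.
\end{proof}

\section{Group-Theoretic Techniques for Finding Pure Partitions}
\label{sec:groups}

We now show how to compute a pure partition in an isomorphism-invariant way.
Its parts cannot in general be ordered invariantly.
We therefore maintain a set of orderings that is described by a group with restricted composition factors.

\subsection{Basics}

Let $\Gamma_d$ be the class of finite groups all of whose non-abelian composition factors have order at most $d$.
Cyclic composition factors are not restricted.
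This class is closed under subgroups, homomorphic images and extensions.
Primitive groups in $\Gamma_d$ of degree $b$ have order at most $b^{c}$, where $c$ depends only on $d$ \cite{BabaiCP82}.
Permutation groups are given by generators, and we use the standard polynomial-time algorithms for orbits, blocks, kernels, images and preimages \cite{Seress03}.

A \emph{labeling} of a set $\Omega$ of size $n$ is a bijection $\lambda\colon \Omega \to [n]$.
A \emph{labeling coset} is a set $\Lambda = \{\theta \circ \lambda \mid \theta \in \Theta\}$, where $\lambda$ is a labeling and $\Theta \leq S_n$.
The group $\Theta$ is determined by $\Lambda$, and we speak of a \emph{$\Gamma_d$-coset} if $\Theta \in \Gamma_d$.

Let $x$ be an object over $\Omega$, such as a coloring or a hypergraph.
We write $\lambda(x)$ for its image over $[n]$.
To \emph{canonize $x$ within $\Lambda$} means to compute a non-empty set of the form $\{\lambda \in \Lambda \mid \lambda(x) = y\}$ in an isomorphism-invariant way.
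That is, the output depends only on $x$ and the set $\Lambda$, and it commutes with renaming the elements of $\Omega$.
If $\Lambda$ is a $\Gamma_d$-coset, so is the output.

\begin{theorem}[Babai and Luks \cite{BabaiL83}]
 \label{thm:string}
 For fixed $d$, colorings of $\Omega$ can be canonized within $\Gamma_d$-cosets in polynomial time.
\end{theorem}

By passing to the induced action and taking preimages, the same holds for colorings of tuples of bounded length.
We also need the extension to hypergraphs, which goes back to Miller \cite{Miller83} (see also \cite{SchweitzerW19}).
Since the literature uses several versions of $\Gamma_d$, we recall the argument.

\begin{theorem}
 \label{thm:hypergraph}
 For fixed $d$, hypergraphs $\CE \subseteq 2^\Omega$ can be canonized within $\Gamma_d$-cosets in time polynomial in $|\Omega|+|\CE|$.
\end{theorem}

\begin{proof}
 For a $\Theta$-invariant window $W \subseteq [n]$, the set $\lambda^{-1}(W)$ is the same for all $\lambda \in \Lambda$.
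 We recursively canonize the trace $\CE_W \coloneqq \{E \cap \lambda^{-1}(W) \mid E \in \CE\}$.
 If $|W| \leq 1$, we return $\Lambda$.

 Suppose that $\Theta$ is intransitive on $W$.
 Let $W_1$ be the orbit of the least element of $W$, and let $W_2 \coloneqq W \setminus W_1$.
 Canonize $\CE_{W_1}$, and within the result canonize $\CE_{W_2}$.
 All remaining labelings map these traces to the same families $\CF_1$ and $\CF_2$.
 Ordering $\CF_1 \times \CF_2$ lexicographically, we see that they induce a $\Gamma_d$-coset of labelings of $\CE_{W_1} \times \CE_{W_2}$.
 The trace $\CE_W$ corresponds to a subset of this product, which we canonize by Theorem \ref{thm:string}.

 Suppose that $\Theta$ is transitive on $W$.
 Choose, in a way that depends only on $\Theta$ and $W$, a system of $b \geq 2$ blocks on which $\Theta$ acts primitively.
 Split $\Lambda$ into at most $b^c$ cosets of the kernel of this action.
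 For each of them, process the blocks one after the other as in the previous paragraph.
 Return the union of those results for which the image of $\CE_W$ is lexicographically least.
 By invariance, this union contains all labelings in $\Lambda$ with that image.

 The transitive case makes at most $b^{c+1}$ calls on windows of size $|W|/b$.
 So the total number of calls is polynomial.
\end{proof}

\subsection{Splitting Along Eigenspaces}

Let $\CP$ be an equitable partition of $G$ and let $P,Q \in \CP$ have density $\delta \coloneqq \delta(P,Q)$.
Let $M$ be the real matrix obtained by subtracting $\delta$ from every entry of the $P \times Q$ adjacency matrix.
Let $E_{P,Q}$ be the matrix of the orthogonal projection onto the eigenspace of $MM^\tp$ for its largest eigenvalue.

\begin{lemma}
 \label{la:eigenspace}
 For every $k \geq 4$ there is a number $t$ such that the following holds.
 If $G$ has VC-dimension at most $k$ and $1/k < \delta < 1-1/k$, then $E_{P,Q}$ has rank at most $t$, and its rows are not all equal.
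\end{lemma}

\begin{proof}
 Take a $\frac{1}{2k}$-sample of $Q$, of length $s = s(k,\frac{1}{2k})$.
 There is a set $X \subseteq P$ of at least $|P|/2^s$ vertices that have the same neighbors in the sample.
 For $u,v \in X$ we have $|(N(u) \mathbin{\triangle} N(v)) \cap Q| < |Q|/(2k)$, and therefore
 \[(MM^\tp)(u,v) = \delta(1-\delta)|Q| - \tfrac12|(N(u) \mathbin{\triangle} N(v)) \cap Q| \geq \frac{|Q|}{2k} - \frac{|Q|}{4k} = \frac{|Q|}{4k}.\]
 The Rayleigh quotient of the characteristic vector of $X$ shows that the largest eigenvalue is at least $|P||Q|/(4k2^s)$.
 The matrix $MM^\tp$ is positive semidefinite and has trace $\delta(1-\delta)|P||Q| \leq |P||Q|/4$.
 So this eigenvalue has multiplicity at most $t \coloneqq k2^s$.

 All columns of $M$ sum to zero.
 Hence the all-ones vector lies in the kernel of $MM^\tp$, and so in the kernel of $E_{P,Q}$.
 A non-zero symmetric matrix with this property does not have all rows equal.
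\end{proof}

\begin{theorem}
 \label{thm:refinement}
 For every $k \geq 4$ there are a number $d$ and a polynomial-time algorithm for the following task.
 Given a vertex-colored graph of VC-dimension at most $k$, compute in an isomorphism-invariant way a $k$-pure partition $\CP$ that refines the coloring, together with a $\Gamma_d$-coset $\Lambda$ of labelings of the set $\CP$.
\end{theorem}

\begin{proof}
 Let $t$ be as in Lemma \ref{la:eigenspace}.
 By Jordan's theorem (see \cite[Chapter 14]{Isaacs76}) there is a number $d$ such that every finite subgroup of $\mathrm{GL}_t(\mathbb C)$ has an abelian normal subgroup of index at most $d$.
 All these groups lie in $\Gamma_d$.

 Initially, $\CP$ consists of the color classes, and $\Lambda$ contains only the labeling that orders them by color.
 While $\CP$ is not $k$-pure, we perform the following round.

 \medskip\noindent\emph{Refining the partition.}
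 For each ordered pair $(P,Q)$ of parts we define a \emph{splitter}.
 It consists of a partition of $P$ into \emph{cells} and a real matrix whose rows and columns are indexed by the cells.
 \begin{enumerate}[label=(\roman*)]
  \item If $\CP$ is not equitable, the cells are determined by the number of neighbors in $Q$. The matrix is diagonal and lists these numbers.
  \item If $\CP$ is equitable and $1/k < \delta(P,Q) < 1-1/k$, two vertices are in the same cell if their rows in $E_{P,Q}$ are equal. The matrix is obtained from $E_{P,Q}$ by removing repeated rows and columns.
  \item Otherwise, $P$ is the only cell and the matrix is zero.
 \end{enumerate}
 The new partition $\CP'$ is the common refinement of all splitters.
 It is strictly finer than $\CP$, in the equitable case by Lemma \ref{la:eigenspace}.
 So the number of rounds is less than the number $n$ of vertices.
 The entries of $E_{P,Q}$ lie in the number field generated by one eigenvalue of a rational matrix.
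 They can be computed and compared exactly in polynomial time by standard methods.

 \medskip\noindent\emph{Labeling the splitters.}
 For each splitter we compute an invariant $\Gamma_d$-coset $\Lambda_{P,Q}$ of labelings of its cells, which is a coset of the automorphism group of its matrix.
 In Cases (i) and (iii) we order the cells by their diagonal entries.

 In Case (ii) we have $E_{P,Q} = E_{P,Q}E_{P,Q}^\tp$.
 So the matrix of the splitter is the Gram matrix of the distinct rows of $E_{P,Q}$, and these rows span a space of dimension at most $t$.
 Its automorphism group acts faithfully on this space by isometries, and thus lies in $\Gamma_d$.
 Every ordered basis chosen among the rows yields a labeling, by sorting the rows according to their inner products with the basis.
 There are at most $n^t$ such labelings, and the automorphisms permute them.
 So those that give the lexicographically least matrix form a coset $\Lambda_{P,Q}$ as required.

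 We call the image of the matrix under $\Lambda_{P,Q}$ the \emph{form} of the splitter.

 \medskip\noindent\emph{Labeling the new partition.}
 Color each pair $(P,Q)$ by the form of its splitter.
 Canonize this coloring within $\Lambda$, and let $\Lambda_1$ be the result.
 Let $\Omega$ be the set of all triples $(P,Q,X)$ where $X$ is a cell of the splitter of $(P,Q)$.
 A choice of $\lambda \in \Lambda_1$ and of $\lambda_{P,Q} \in \Lambda_{P,Q}$ for all pairs gives a labeling of $\Omega$, by sorting according to $(\lambda(P),\lambda(Q),\lambda_{P,Q}(X))$.
 All $\lambda \in \Lambda_1$ place the same form at a given pair of positions.
 So these labelings form a labeling coset.
 Its group is an extension of the direct product of the automorphism groups of the forms by the group of $\Lambda_1$, and hence lies in $\Gamma_d$.

 Each vertex $v$ defines the hyperedge $\{(P,Q,X) \in \Omega \mid v \in X\}$, and the distinct hyperedges correspond to the parts of $\CP'$.
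 We canonize this hypergraph within the coset just constructed, using Theorem \ref{thm:hypergraph}.
 All remaining labelings map it to the same hypergraph, whose edges we order lexicographically.
 In this way they induce a $\Gamma_d$-coset of labelings of $\CP'$, which is the new $\Lambda$.

 Every step is isomorphism-invariant and takes polynomial time.
\end{proof}

\section{Isomorphism Test for Graphs Excluding a Vertex-Minor}
\label{sec:algorithm}

It remains to combine the refinement procedure with the bound on the number of pieces.

\begin{proof}[Proof of Theorem \ref{thm:tame}]
 Let $G$ be a $k$-tame graph with $n \geq 2$ vertices and vertex-coloring $\chi$.
 A \emph{state} is a pair $\sigma = (Z,\pi)$, where $Z \subseteq V(G)$ is non-empty and $\pi$ is a linear order on the boundary classes of $Z$.
 For $u \in Z$ let $\pi(u)$ be the position of its class.
 Let $G_\sigma$ be the graph $G[Z]$ in which each vertex $u$ has color $(\chi(u),\pi(u))$.
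 We recursively compute a canonical form $\kappa(\sigma)$ of $G_\sigma$ and store it, so that no state is processed twice.
 The initial state has $Z = V(G)$ and a single boundary class.
 If $|Z| = 1$, there is nothing to do.
 Otherwise we compute, for every $v \in Z$, a labeled copy $\kappa(\sigma,v)$ of $G_\sigma$, and let $\kappa(\sigma)$ be the lexicographically least of these copies.

 \medskip\noindent\emph{Decomposing.}
 Give $v$ a color of its own in $G_\sigma$ and apply Theorem \ref{thm:refinement}.
 We obtain a $k$-pure partition $\CP$ of $G[Z]$ and a $\Gamma_d$-coset $\Lambda$.
 Every part of $\CP$ lies within a boundary class of $Z$, so every vertex outside $Z$ is adjacent to all or none of it.
 Adding these vertices as singleton parts therefore gives a $k$-pure partition of $G$.
 A vertex that forms a singleton part is isolated in the flipped graph.
 Hence every piece of $\CP$ is also a piece of a $k$-pure partition of $G$.
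 For the same reason $\{v\}$ is a piece, and so all pieces of $\CP$ are proper subsets of $Z$.

 Let $Y$ be a piece of $\CP$ and let $\CR$ be its region.
 Boundary classes of $Y$ are taken in $G$.
 Two vertices of $Y$ are in the same class exactly if they have the same value of $\pi$ and the same neighbors in $Z \setminus Y$.
 For each $P \in \CR$, the non-empty set $P \cap Y$ lies in a single class.
 So the boundary classes of $Y$ induce a partition of $\CR$.
 This partition is the same for all pieces of $\CR$.
 Indeed, if $\CR$ has several pieces, then every part of $\CP$ has a vertex outside $Y$, and so two parts of $\CR$ are equivalent exactly if they have the same value of $\pi$ and the same row in $F$.

 A \emph{transversal} of $\CR$ is a tuple $\bar P = (P_1,\dots,P_j)$ that lists exactly one part from each class of this partition.
 We have $j \leq 2^k$ by Lemma \ref{la:few-pieces}.
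 For every piece $Y$ of $\CR$, the transversal orders the boundary classes of $Y$ and thus defines a state $(Y,\bar P)$.
 We compute $\kappa(Y,\bar P)$ recursively for all these states.

 \medskip\noindent\emph{Combining the results.}
 Define a coloring $x$ of the tuples of at most $2^k$ parts of $\CP$ that records
 \begin{itemize}
  \item for each part $P$, the value of $\pi$ on $P$,
  \item for each pair $(P,Q)$, the value $F(P,Q)$ and whether $P$ and $Q$ lie in the same region, and
  \item for each tuple $\bar P$, whether it is a transversal of a region $\CR$ and, if so, the multiset of all $\kappa(Y,\bar P)$ where $Y$ is a piece of $\CR$.
 \end{itemize}
 Canonize $x$ within $\Lambda$ by Theorem \ref{thm:string}, and let $\lambda$ be any of the resulting labelings.

 We build $\kappa(\sigma,v)$ from $\lambda(x)$ alone.
 Go through the regions in the order of their least label.
 For each region $\CR$, take its lexicographically least transversal $\bar P = (P_1,\dots,P_j)$ and list the graphs $\kappa(Y,\bar P)$, with multiplicities, in sorted order.
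 Take the disjoint union of all listed graphs, and number its vertices consecutively.
 If a vertex has color $(a,i)$ in a graph $\kappa(Y,\bar P)$, we call $P_i$ its \emph{representative}.
 We recolor this vertex by $(a,p)$, where $p$ is the value of $\pi$ on $P_i$.
 Finally, we join two vertices from different listed graphs exactly if their representatives $P$ and $Q$ satisfy $F(P,Q) = 1$.

 \begin{claim}
  The graph $\kappa(\sigma,v)$ is isomorphic to $G_\sigma$, and $\kappa(\sigma)$ depends only on the isomorphism type of $G_\sigma$.
 \end{claim}
 \begin{proof}
  We use induction on $|Z|$.
  So we may identify each listed graph with the corresponding graph $G_{(Y,\bar P)}$.
  Then adjacency within each piece is correct.
  For $u \in Y$ with representative $P$, choose $u' \in P \cap Y$.
  The vertices $u$ and $u'$ have the same neighbors outside $Y$.
  In particular $\pi(u) = \pi(u')$, so $u$ receives the correct color.
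  Now let $u$ and $w$ lie in different pieces.
  Then $uw$ is an edge of $G$ if and only if $u'w$ is, and this holds if and only if $u'w'$ is.
  As $u'$ and $w'$ lie in different pieces, the last condition means $F(P_{u'},P_{w'}) = 1$.
  So adjacency between pieces is correct as well.

  The boundary classes of a piece, and hence all colored graphs in the recursive calls, are determined by $G_\sigma$ without further reference to $G$.
  By induction and Theorem \ref{thm:refinement}, the triple $(\CP,\Lambda,x)$ is obtained from $(G_\sigma,v)$ in an isomorphism-invariant way.
  So $\lambda(x)$, and with it $\kappa(\sigma,v)$, depends only on the isomorphism type of $(G_\sigma,v)$.
  Minimizing over $v$ completes the induction.
 \end{proof}

 \noindent\emph{Running time.}
 In every state other than the initial one, the set $Z$ is a piece of some $k$-pure partition of $G$.
 By Lemma \ref{la:few-pieces}, at most $1 + (2^k)!\cdot n^c$ states are ever reached.
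 For each of them we try at most $n$ vertices $v$.
 Apart from the recursive calls, each trial takes polynomial time by Theorems \ref{thm:string} and \ref{thm:refinement}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
 The first statement follows from Theorems \ref{thm:tame} and \ref{thm:vertex-minor-tame}.
 A proper vertex-minor-closed class excludes some graph $H$, and two of its members are isomorphic exactly if their canonical forms are equal.
\end{proof}

Since arbitrary vertex colors are allowed, the usual individualization argument also computes an isomorphism and generators for the automorphism group in polynomial time.

\section{Conclusion}

We showed that isomorphism testing and canonization take polynomial time on every proper vertex-minor-closed class.
The algorithm uses only two properties of its input, bounded VC-dimension and bounded rank of regions, and graphs excluding a topological subgraph have both properties as well.

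Our exponent results from repeated applications of Ramsey-type theorems and is very large.
We have not tried to optimize it.
In particular, our results do not answer the question from \cite{Neuen20} whether time $n^{\polylog(k)}$ suffices for graphs of rank-width $k$.

It would also be interesting to identify further tame classes, and classes closed under pivot-minors are a natural next step.
GI is as hard as in general on any such class that contains the $1$-subdivision of every graph.
Is it solvable in polynomial time on all the others?
The construction of bundles applies without change, but our proof of Lemma \ref{la:matching} relies on local complementations at single vertices.

\end{document}
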